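\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}\newcommand{\cN}{\mathcal N}\newcommand{\cT}{\mathcal T}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\DeclareMathOperator{\rate}{rate}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}

\title{The minimally subtracted $\phi^4$ beta function grows at the instanton rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

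\begin{document}

\begin{abstract}
For every $N\ge1$, the Borel transform of the minimally subtracted beta function of $O(N)$ symmetric $\phi^4$ theory is shown to have exactly the radius of convergence predicted by instantons. The first renormalon, which would lie strictly closer to the origin, is therefore absent, and the Wilson--Fisher $\eps$-expansion of the correction to scaling exponent diverges at the predicted rate. In theories with only exponentially many graphs, such as the planar theory, the minimally subtracted beta function converges. The proof rewrites the theory, with all its vertex insertions, as a single scale Dyson-Schwinger system with values in a Banach space.
\end{abstract}

\maketitle

\section{Introduction}

The chord diagram expansion of Hihn and Yeats \cite{HY} solves a large family of Dyson-Schwinger equations order by order in the coupling. Tubings have since extended it to all single scale equations \cite{tubings,OHY}, leaving general vertex insertions as the main open case. A principal reason for wanting such solutions is to understand perturbation theory at large order, where two mechanisms cause factorial growth. There are factorially many graphs, and their sum is expected to be governed by instantons \cite{Li,BLZ}. In addition, repeated insertion makes individual graphs factorially large, which gives renormalons \cite{tH}. Equations with finitely many primitives isolate the second mechanism \cite{BDY}, and Kreimer and Yeats \cite{KY} described how the two compete.

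Normalize the coupling of $O(N)$ symmetric $\phi^4$ theory so that $\beta(g)=\sum\beta_kg^k=\frac{N+8}{3}g^2+\cdots$. The instanton should give a singularity of the Borel transform at $-1$. Renormalons would lie at positive multiples of $6/(N+8)$, so the first of them would dominate. A long-standing conjecture says that the renormalization group functions of minimal subtraction escape renormalons, see \cite{Be}. It underlies the asymptotic formula of \cite{MWB} and the usual resummation of critical exponents \cite{KP}. The evidence comes from large $N$ \cite{Br}, a tropical model \cite{BP}, and the seven known loop orders, whose interpretation is still discussed \cite{DM,Sh}.

Our main result, Theorem~\ref{main}, is that in minimal subtraction
\[
\limsup_{k\to\infty}\bigl(|\beta_k|/k!\bigr)^{1/k}=1\qquad\text{for every real }N\ge1 .
\]
This concerns the full theory, with no truncation. The upper bound excludes every renormalon closer to the origin than the instanton. The lower bound shows that the counterterms do not cancel the growth in the number of graphs, so that the $\eps$-expansion diverges. We also show that no factorial growth remains when the number of graphs is exponential (Theorem~\ref{conv}), and we solve the equations of \cite{HY} in minimal subtraction by a quadrature (Proposition~\ref{HYsol}).

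The closest rigorous results are upper bounds for the massive theory with momentum subtraction. De Calan and Rivasseau \cite{dCR} proved that its Borel transform exists near the origin. Magnen, Nicol\`o, Rivasseau and S\'en\'eor \cite{MNRS} proved the instanton bound for the part of the series without renormalons, and David, Feldman and Rivasseau \cite{DFR} deduced analyticity in the disc reaching the first renormalon. We know of no earlier proof of either half of our result. We borrow several ideas. Expanding in running couplings removes renormalons from the amplitudes \cite{tH2,GN,FMRS}. At a fixed point these couplings are constant, a fact used in \cite{GMR} to prove analyticity in $\eps$ for a fermionic model. Critical exponents can be read off from skeleton equations \cite{VPH}. The upper bound in Proposition~\ref{rateP} is a version of the bound of \cite{MNRS}, which we prove directly.

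\medskip

Section~\ref{secDSE} evaluates a Dyson-Schwinger equation at its fixed point. Section~\ref{seccore} introduces cores, which take the place of primitive graphs, and Section~\ref{secvertex} uses them to write the equations of $\phi^4$ theory. Section~\ref{secseries} collects facts on divergent series, and Section~\ref{seccount} finds the growth of the sum over cores. Section~\ref{secmain} contains the main result, and a short conclusion lists what remains open.

\section{Dyson-Schwinger equations}\label{secDSE}

The equation solved in \cite{HY} is
\[
G(x,L)=1-\sum_{k\ge1}x^kG(x,\partial_{-\rho})^{1-sk}(e^{-L\rho}-1)F_k(\rho)\big|_{\rho=0}.
\]
With $t=e^{-L}$, $\theta=t\partial_t$ and $A_k(\rho)=\rho F_k(\rho)$, it implies $\theta G=-\sum_k x^kA_k(\theta)G^{1-sk}$. In dimension $d=4-2\eps$ the kernels depend on $\eps$, the bare coupling $g_0$ appears only through $X=g_0t^\eps$, and $\theta=\eps X\partial_X$. The bare equation is
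\begin{equation}\label{HYbare}
\theta G=-\sum_{k\ge1}A_k(\eps;\theta)\bigl(X^kG^{1-sk}\bigr),\qquad G=1+O(X).
\end{equation}
For several insertion places we need the following notation.

\begin{definition}\label{mellin}
Let $\Phi(\eps;\sigma_1,\dots,\sigma_m)$ be a power series. Define a multilinear operation on $\CC((\eps))[[X]]$ by
\[
\Phi[X^{n_1},\dots,X^{n_m}]=\Phi(\eps;n_1\eps,\dots,n_m\eps)X^{n_1+\dots+n_m}.
\]
Thus $\sigma_i$ becomes $\theta$ acting on the $i$th argument. The arguments may also take values in Banach spaces, the coefficients of $\Phi$ then being multilinear maps.
\end{definition}

Minimal subtraction provides series $Z_g,Z\in1+g\eps^{-1}\CC[\eps^{-1}][[g]]$ such that, with $X=gZ_g$,
\begin{equation}\label{RG}
\theta g=g\,(\eps-b(g)),\qquad \theta Z=-\gamma(g)Z,
\end{equation}
where $b,\gamma\in g\CC[[g]]$ do not depend on $\eps$. The beta function is $\beta=2gb$. Renormalizability says that each Green function lies in one of the spaces $\cO_j=Z^j\CC[[\eps,g]]$.

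We will always have $b_1=b'(0)\ne0$. Define series in $\eps$ by
\[
b(g_*)=\eps,\qquad \gamma_*=\gamma(g_*),\qquad \omega=g_*b'(g_*)=\eps+O(\eps^2).
\]
In $\phi^4$ theory, $2\gamma_*$ is the Wilson--Fisher exponent $\eta$, and $2\omega$ is the correction to scaling exponent. Since $b$ is independent of $\eps$, it can be recovered from $b_1$ and $\omega$ by integrating
\begin{equation}\label{quad}
d\log g_*=d\eps/\omega .
\end{equation}
So it is enough to understand an equation to first order around its fixed point.

\begin{lemma}\label{fix}
If $f_i\in\cO_{j_i}$, then $\Phi[f_1,\dots,f_m]\in\cO_{j_1+\dots+j_m}$. For each $j$, define $\pi:\cO_j\to\CC[[\eps]][\xi]/(\xi^2)$ by substituting
\[
g\mapsto g_*(1+\xi),\qquad Z\mapsto1+\omega^{-1}g_*\gamma'(g_*)\,\xi .
\]
Then $\pi\Phi[f_1,\dots,f_m]$ is obtained by applying $\Phi$ to $\pi f_1,\dots,\pi f_m$, with $\sigma_i$ acting on the $i$th argument as $-j_i\gamma_*-\omega\xi\partial_\xi$.
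\end{lemma}

\begin{proof}
We have $\theta(Z^jf)=Z^j\bigl(g(\eps-b)\partial_g-j\gamma\bigr)f$, and this operator raises the total degree in $\eps$ and $g$. So the expansion of $\Phi$ in powers of $\theta$ converges formally. Its sum agrees with Definition~\ref{mellin}, because modulo any power of $X$ it converges $\eps$-adically. The substitution $\pi$ is multiplicative and continuous. The rule $\pi\theta=(-j\gamma_*-\omega\xi\partial_\xi)\pi$ holds on $g$ and $Z$ by \eqref{RG}, and hence on every $\cO_j$.
\end{proof}

For \eqref{HYbare}, minimal subtraction has $Z_g=Z^{-s}$ and $G\in\cO_{-1}$, see \cite{Ba}.

\begin{prop}\label{HYsol}
Suppose \eqref{HYbare} has finitely many terms, each $A_k$ is holomorphic at the origin, and $sA_1(0;0)\ne0$. Then $\gamma_*=\eps/s$, and $\omega$ is found by eliminating $u=O(\eps)$ from
\[
\gamma_*=-\sum_kA_k(\eps;\gamma_*)u^k,\qquad
\gamma_*-\omega=-\sum_k(1-sk)A_k(\eps;\gamma_*-\omega)u^k .
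\]
In particular $\beta$ and $\gamma$ converge.
\end{prop}

\begin{proof}
Applying $\theta$ to $X=gZ^{-s}$ gives $b=s\gamma$. Hence $\pi Z=1+\xi/s$, $\pi X=g_*$, and $\pi G=G_0(1+G_1\xi)$ with $G_1=-1/s+O(\eps)$. Apply Lemma~\ref{fix} to \eqref{HYbare} and put $u=g_*G_0^{-s}$. Convergence follows from the implicit function theorem and \eqref{quad}.
\end{proof}

\begin{example}
Take $s=2$ and the single kernel $A_1=1/(1-\rho)$. With kinematic subtraction, $-\gamma$ is the divergent series $x+x^2+4x^3+27x^4+\cdots$ of rooted connected chord diagrams. With minimal subtraction, $\gamma(1-\gamma)+\sigma(1-\sigma)=0$ where $\sigma=\gamma-2g\gamma'$. This gives the convergent series $-\gamma=g+g^2+2g^3+\cdots$.
\end{example}

\section{Skeletons and cores}\label{seccore}

From now on $G$ denotes a graph with vertex set $V$, edge set $E$, and $n$ vertices. Every vertex has four half-edges. Unpaired half-edges are called legs; they are labelled and are fixed by automorphisms. For $U\subseteq V$ let $E(U)$ be the set of edges inside $U$, and put $\partial U=4|U|-2|E(U)|$.

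\begin{definition}
A \emph{skeleton} is a connected graph with two or four legs and $n\ge2$, such that $\partial U\ge4$ for every nonempty $U\subsetneq V$.
\end{definition}

Inserting a four-leg skeleton $G'$ at a vertex $v$ of a skeleton $G$ gives a skeleton $G\circ_vG'$, by the submodularity of $\partial$. Conversely, a set $U\subsetneq V$ with $|U|\ge2$ and $\partial U=4$ spans a skeleton, and contracting it leaves a skeleton.

\begin{definition}
A \emph{model} consists of a finite set $\cT$ of \emph{types} on four half-edges, permuted transitively by $S_4$, and a class of skeletons whose vertices carry types. Each member has a weight $w>0$, and each four-leg member induces a type on its legs, compatibly with relabelling. We require the following.
\begin{itemize}
\item If $G'$ induces the type of the vertex $v$ of $G$, then $G\circ_vG'$ is a member. It has weight $w(G)w(G')$ and induces the same type as $G$.
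\item Every set $U$ as above in a member arises from such an insertion.
\item There are members with $n=2$ having two legs (sunsets) and four legs (bubbles).
\end{itemize}
For two legs put $c_G=|\cT|^{-n}w(G)/|\Aut G|$. For four legs put $c_G=|\cT|^{1-n}w(G)/|\Aut G|$, and sum only over members inducing one fixed type.
\end{definition}

\begin{example}
In the \emph{$O(N)$ model}, with $N\ge1$, the types are the three pairings and all skeletons are allowed. The pairings split the edges into closed circuits and paths joining legs, and $w=N^{\#\text{circuits}}$. Let $w_N(G)\in[1,N^{2n}]$ be the average of $w$ over the types on an untyped graph $G$. When a summand ignores types and leg labels, we may replace $c_G$ by $w_N(G)/|\Aut G|$ and sum over untyped graphs. Wick's theorem in zero dimensions, with $\lceil N\rceil$ components, gives
\begin{equation}\label{zero}
\sum_{|V|=n}\frac{w_N(G)}{|\Aut G|}\le n^{O(1)}(2/3)^nn!\le C_N\,n! .
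\end{equation}
In the \emph{planar model} the types are the cyclic orders, the members are the plane skeletons with all legs in one face, and $w=1$.
\end{example}

The bare propagator of a model is $\Delta(t)/p^2$ with $t=1/p^2$. It is defined by the skeleton expansion
\begin{equation}\label{skel}
\frac{p^2}{\Delta}=p^2-\sum_{G\text{ two-leg}}c_G(-g_0)^n\int\prod_{\text{loops}}\frac{d^dk}{\pi^{d/2}}\prod_e\frac{\Delta(1/k_e^2)}{k_e^2}.
\end{equation}
We use the standard theorem on dimensional renormalization \cite{BM,Co} in this form: \emph{the minimal counterterms $Z_g$ and $Z$ satisfy \eqref{RG}, and $\Delta\in\cO_1$.} The theorem holds graph by graph, and the conditions on a model collect the counterterms into these two series. We have $\gamma=O(g^2)$, and $b_1>0$ is the sum of $c_G$ over the bubbles. In the $O(N)$ model $b_1=(N+8)/6$.

Now give the edges lengths $\alpha_e>0$, the Schwinger parameters, and write $|\alpha|=\sum\alpha_e$. For $U\subsetneq V$ let $\tau(U)$ be the smallest length of an edge leaving $U$, and put $\tau_v=\tau(\{v\})$. Fix $0<c\le1/100$. Constants $C$ may depend on $c$ and on the model.

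\begin{definition}
A \emph{cluster} is a set $U\subsetneq V$ with $|U|\ge2$, $\partial U=4$, and $\alpha_e<\tau(U)$ for all $e\in E(U)$. Proceeding by induction on inclusion, the \emph{size} of $U$ is the total length of those edges of $E(U)$ which lie in no smaller tight cluster, and $U$ is \emph{tight} if its size is less than $c\,\tau(U)$. The size of $G$ is defined in the same way. We call $(G,\alpha)$ a \emph{core} if it has no tight cluster.
\end{definition}

Thus $(G,\alpha)$ is a core exactly when $\sum_{E(U)}\alpha_e\ge c\,\tau(U)$ for every cluster $U$.

\begin{lemma}\label{decomp}
Every skeleton with lengths is obtained in exactly one way from a core, by inserting at each vertex $v$ either nothing or a four-leg skeleton of size less than $c\tau_v$. Its size is the total length of the core.
\end{lemma}

\begin{proof}
A cluster is a component of the graph of edges shorter than some threshold, so clusters are nested or disjoint. The longest edge of a graph lies in no cluster, so the size is at least the largest length. An inserted graph is therefore a cluster. The clusters inside it are its own, with unchanged $\tau$, and so it is tight. The clusters not contained in an inserted graph correspond to those of the core. By induction they keep their sizes, so they are not tight. Hence the inserted graphs are the maximal tight clusters. Conversely, if we contract the maximal tight clusters, the total length of each remaining cluster is its former size, so we obtain a core.
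\end{proof}

Let $\Psi=\sum_T\prod_{e\notin T}\alpha_e$, summed over spanning trees. For $\alpha_e=e^{-y_e}\le1$ and $u>0$, let $H_u=\{e:y_e>u\}$. For a set of edges $H$, let $h(H)$ be its loop number and let $\partial H$ be four times the number of vertices it meets, minus $2|H|$. Put
\[
\cL(y)=\int_0^\infty\partial H_u\,du=\sum_v\sum_{f\ni v}(y_v-y_f).
\]
Here $f$ runs over half-edges, $y_f=0$ on legs, and $y_v=\max_{f\ni v}y_f$. Also put $d_T(u)=|H_u\setminus T|-h(H_u)\ge0$. For connected $K$ we have $|K|-2h(K)=\partial K/2-2$, and therefore
\begin{equation}\label{trop}
I(y):=\frac{\prod_e\alpha_e}{\Psi^2}=\Theta^{-2}\exp\Bigl(-\int_0^\infty\sum_K\bigl(\tfrac12\partial K-2\bigr)du\Bigr),\qquad
\Theta=\sum_Te^{-\int d_T(u)du},
\end{equation}
where $K$ runs over the components of $H_u$. A minimal spanning tree has $d_T=0$, so $1\le\Theta\le4^n$.

For lengths considered up to scale, $\cL$ is computed after scaling to $\max\alpha=1$. Let $d'\alpha$ be the measure on $\{|\alpha|=c\}$ for which Lebesgue measure at $\lambda\alpha$ is $\lambda^{|E|-1}d\lambda\,d'\alpha$.

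\begin{lemma}\label{power}
Let $G$ be a four-leg skeleton.
\begin{enumerate}
\item $\int_{\mathrm{cores}}e^{\cL/12}\,\Psi^{-2}d'\alpha\le C^n$.
\item On $\{|\alpha|=c\}$, each $\log\alpha_e$ and the two quantities
\[
L_1=\log\Psi-\sum_v\log\tau_v,\qquad L_2=\sum_e\log\alpha_e-2\sum_v\log\tau_v
\]
are $O(n+\cL)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scale to $\min y=0$, where the measure in (1) becomes $I(y)dy$. A component with $\partial K\ge6$ has $\partial K/2-2\ge\partial K/6$. Any other component is a cluster $U$ with $\tau(U)\ge e^{-u}$, so in a core it has $\sum_{E(U)}\alpha_e\ge ce^{-u}$. There are at most $c^{-1}\sum_{e\in H_u}e^{u-y_e}$ such components, and this bound has integral at most $2n/c$. Hence $I\le C^ne^{-\cL/6}$. Choose the edge with $y_e=0$ and take as variables the differences of $y$ along a spanning tree of the line graph. Their absolute values sum to at most $3\cL$, which proves (1).

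In the same normalization, $y_e\le\cL$, $L_2=\cL/2$, and $L_1=\log\Theta+\int\sum_K(\partial K/2-1)du$. The functions $e^{L_1}$ and $e^{L_2}$ are homogeneous of degrees $-1$ and $-2$, so rescaling to $|\alpha|=c$ changes these logarithms by $O(\log n)$.
\end{proof}

For a two-leg skeleton let $R$ be the effective resistance between the legs, the edges having resistances $\alpha_e$.

\begin{lemma}\label{cut}
Cutting the longest edge $e_0$ of a two-leg core $G$ gives a four-leg core $G'$ with the same $\tau_v$. Scale $G'$ to total length $c$, and write $\alpha_{e_0}=\lambda^{-1}\max_{G'}\alpha$ with $0<\lambda\le1$. Then
\[
R\,\Psi_G^{-2}\,|d\alpha_{e_0}|\le\diam(G')\,\Psi_{G'}^{-2}\,d\lambda,
\]
and the logarithms of $\alpha_{e_0}$, $R$ and $\Psi_G/\Psi_{G'}$ are $O(n+\cL(G')+|\log\lambda|)$.
\end{lemma}

\begin{proof}
The graph $G$ has no bridge and cutting does not decrease $\partial U$, so $G'$ is a skeleton. A cluster of $G'$ is a cluster of $G$ with the same edges and the same $\tau$. The estimates follow from $\alpha_{e_0}\le\Psi_G/\Psi_{G'}\le\alpha_{e_0}+c$ and $\frac13\min\alpha\le R\le\diam(G')\max_{G'}\alpha$.
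\end{proof}

\section{Vertex insertions}\label{secvertex}

An inserted graph affects its surroundings only through a quadratic form in the momenta on its legs. Let $\DD$ be the ball of operator norm less than $1/16$ in the space of complex quadratic forms on $\{k\in\RR^4:\sum k_i=0\}$. Given $Q_v\in\DD$ at each vertex of a skeleton, define the energy of a flow $k$, conserved at the vertices and allowed to use the legs, by
\[
\cE(k)=\sum_e\alpha_ek_e^2+\sum_v\tau_vQ_v(k_v).
\]
Here $k_v$ lists the four flows into $v$. Write the determinant of $\cE$ on an integral basis of cycles as $\Psi J(\alpha,Q)$, so that $J(\alpha,0)=1$. Let $Q_G(\alpha,Q)$ be the Schur complement, which is a form in the leg flows. For two legs it is a number $R(\alpha,Q)$, and $R(\alpha,0)=R$.

Schur complements can be taken in stages. So if graphs $G_v$ are inserted into $G$ and $Q_v=Q_{G_v}(\alpha,0)/\tau_v$, then the resulting graph has
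\begin{equation}\label{schur}
\text{polynomial }\ \Psi_GJ(\alpha,Q)\prod_v\Psi_{G_v}\qquad\text{and form }\ Q_G(\alpha,Q).
\end{equation}

\begin{lemma}\label{forms}
If $m$ of the $Q_v$ are nonzero, then $|\log J|\le m$. For four legs, $\|Q_G(\alpha,Q)\|\le3|\alpha|$. For two legs, $|R(\alpha,Q)/R-1|\le4/5$.
\end{lemma}

\begin{proof}
Let $\cE_0=\sum\alpha_e|k_e|^2$ and $\cN=\sum\tau_v|k_v|^2$. The vertex part of $\cE$ has norm at most $1/16$ relative to $\cN$, and $\cN\le2\cE_0$ on cycles. So $J$ is the determinant of the identity plus a matrix of norm at most $1/8$ and rank at most $3m$. This gives the first claim.

For four legs, route the leg flows $p$ through a spanning tree. Then $\cE_0\le|\alpha||p|^2$ and $\cN\le3|\alpha||p|^2$, so
\[
\|Q_G\|\le\Bigl(1+\tfrac3{16}+\tfrac87\bigl(1+\tfrac{\sqrt6}{16}\bigr)^2\Bigr)|\alpha|\le3|\alpha| .
\]
For two legs, each leg flow is a sum of three edge flows, so $\cN\le8\cE_0$ on all flows. Using the electrical flow, which is $\cE_0$-orthogonal to the cycles, bounds the relative change in $R$ by $\frac12+\frac87\cdot\frac14$.
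\end{proof}

By induction using Lemma~\ref{decomp} and \eqref{schur}, $\|Q_G(\alpha,0)\|$ is at most three times the size of $G$. So the forms of tight clusters, divided by $\tau_v$, do lie in $\DD$.

Let $\mathbb V$ be the closed span of the evaluations $\delta_Q$ in the dual of the space of bounded holomorphic functions on $\DD$. The Schwarz lemma gives $\|\delta_{\lambda Q}-\delta_0\|\le2\lambda$ for $Q\in\DD$ and $0\le\lambda\le1$. A bounded holomorphic map $F$ from $\DD^n$ to a Banach space defines a multilinear map on $\mathbb V^n$ by $(\delta_{Q_v})_v\mapsto F(Q)$. Applying the Hahn--Banach theorem one variable at a time shows that its norm is $\sup\|F\|$. We identify $F$ with this multilinear map.

Put $D=\Gamma(1+\theta)^{-1}\Delta$, so that the propagator is $\int_0^\infty D(\alpha)e^{-\alpha p^2}d\alpha$. Define a series in $X$ with values in $\mathbb V$ by
\begin{equation}\label{Vdef}
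\mathsf V(t)=-X\delta_0+t^\eps\sum_{G\text{ four-leg}}c_G(-g_0)^n\int_{\text{size}<ct}\Psi^{\eps-2}\,\delta_{Q_G(\alpha,0)/t}\prod_eD(\alpha_e)\,d\alpha_e .
\end{equation}
Each coefficient converges absolutely for small $\eps>0$. Indeed, the factor $\Psi^\eps$ adds $\eps h(K)$ to each term $\partial K/2-2$ of \eqref{trop}, which makes them all positive.

\begin{definition}\label{ampl}
Attach variables $\sigma_e$ and $\sigma_v$ to the edges and vertices, with sum $\sigma$, and let
\[
F_G=(\Psi J)^{\eps-2}\prod_e\alpha_e^{\sigma_e}\prod_v\tau_v^{\sigma_v-\eps}.
\]
For four legs define
\[
A_G=\int_{\text{cores}}F_G\,d'\alpha,\qquad
B_G=\int_0^1\frac{d\lambda}{\lambda}\lambda^{\sigma-\eps}\int_{\text{cores}}F_G\,\bigl(\delta_{\lambda Q_G(\alpha,Q)}-\delta_0\bigr)\,d'\alpha .
\]
For two legs define $S_G=\int_{\text{cores}}F_G\,R(\alpha,Q)^{1-\sigma}d'\alpha$.
\end{definition}

The last integral is scale invariant, so it may be computed in the normalization of Lemma~\ref{cut}. By Lemmas~\ref{power}, \ref{cut} and \ref{forms}, all three are multilinear maps on $\mathbb V^n$, holomorphic in $(\eps,\sigma_e,\sigma_v)$ near the origin. Write $A_G[D,\mathsf V]$ for the operation of Definition~\ref{mellin} with $D$ on every edge and $\mathsf V$ at every vertex. Let $\kappa(\sigma)=-1/\Gamma(\sigma-1)=\sigma+O(\sigma^2)$.

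\begin{prop}\label{system}
There is a scalar series $\ell=-X+O(X^2)$ such that
\begin{align}
(\theta-\eps)\ell&=\sum c_GA_G[D,\mathsf V],\label{eqA}\\
\mathsf V-\ell\delta_0&=\sum c_GB_G[D,\mathsf V],\label{eqB}\\
\kappa(\theta)\Delta^{-1}&=\sum c_GS_G[D,\mathsf V].\label{eqS}
\end{align}
Moreover $D\in\cO_1$, and $Z^2\ell$ and $Z^2\mathsf V$ are power series in $\eps$ and $g$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{decomp} and \eqref{schur} to \eqref{Vdef}. The insertions at a vertex $v$ of the core sum to $\tau_v^{-\eps}\mathsf V(\tau_v)$. Write the lengths of the core as $t\lambda\alpha$ with $|\alpha|=c$ and $\lambda<1$. The core $G$ then contributes $c_G\bigl((\sigma-\eps)^{-1}A_G\delta_0+B_G\bigr)[D,\mathsf V]$. This gives \eqref{eqA} and \eqref{eqB}, and shows inductively that the coefficients are meromorphic at $\eps=0$.

In a term of order $g_0^m$ of \eqref{skel}, integration over the overall scale of the Schwinger parameters gives $\Gamma(m\eps-1)(p^2R)^{1-m\eps}$. The remaining integral converges absolutely for small $\eps>0$, as above. Fix its scale by setting the size equal to $c$, and decompose it in the same way. This gives $\Delta^{-1}=1-\Gamma(\theta-1)\sum c_GS_G[D,\mathsf V]$, and hence \eqref{eqS}.

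We have $D\in\cO_1$ and $\kappa(\theta)\Delta^{-1}\in\cO_{-1}$ by Lemma~\ref{fix}. Let $k\ge2$ and suppose that $Z^2\ell$ and $Z^2\mathsf V$ have no poles in $\eps$ below order $g^k$. By \eqref{eqB}, $Z^2(\mathsf V-\ell\delta_0)$ has none at order $g^k$. Consider the coefficient of $g^{k+1}$ in $Z$ times \eqref{eqS}. The coefficient $\ell_k$ of $Z^2\ell$ enters only through sunsets, multiplied by a power series in $\eps$ with constant term $-2\sum_{\text{sunsets}}c_G\int R\Psi^{-2}d'\alpha\ne0$. Nothing else in this coefficient has a pole, so $\ell_k$ has none.
\end{proof}

We can now apply $\pi$. Since $\gamma=O(g^2)$, after multiplying $\xi$ by a unit of $\CC[[\eps]]$ we can write
\[
\pi D=D_0(1+r\xi),\qquad \pi\ell=D_0^{-2}x(1+\xi),\qquad \pi(\mathsf V-\ell\delta_0)=D_0^{-2}(\nu+\dot\nu\xi),
\]
with $D_0=1+O(\eps)$, $r=O(\eps)$ and $x=-g_*(1+O(\eps))$. We take $x$ as the independent variable, so that $\eps$ and $\omega$ are both $-b_1x+O(x^2)$.

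Let $\cA$ be $\sum c_GA_G$ evaluated at $\sigma_e=-\gamma_*$ and $\sigma_v=2\gamma_*$, with $x\delta_0+\nu$ at every vertex. Let $\dot\cA$ be the same sum with one edge or vertex marked in all possible ways. The marked variable is decreased by $\omega$. A marked vertex carries $x\delta_0+\dot\nu$, and a marked edge carries a factor $r$. Define $\cB,\dot\cB,\cS,\dot\cS$ likewise. The powers of $D_0$ cancel, and Lemma~\ref{fix} turns Proposition~\ref{system} into
\begin{equation}\label{six}
\begin{aligned}
(2\gamma_*-\eps)x&=\cA, &\nu&=\cB, &\frac{\kappa(\gamma_*)}{\Gamma(1-\gamma_*)}&=\cS,\\
(2\gamma_*-\eps-\omega)x&=\dot\cA,\quad &\dot\nu&=\dot\cB,\quad &-r\,\frac{\kappa(\gamma_*-\omega)\Gamma(1-\gamma_*-\omega)}{\Gamma(1-\gamma_*)^2}&=\dot\cS .
\end{aligned}
\end{equation}
Renormalons come from high powers of $\theta$, and these equations contain no derivatives.

\section{Factorially divergent series}\label{secseries}

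For $f=\sum f_kx^k$ let $\rate f=\limsup(\|f_k\|/k!)^{1/k}$ and $|f|=\sum\|f_k\|x^k$. Write $f\preceq F$ if $\|f_k\|\le F_k$ for all $k$.

Fix $a>0$ and a positive sequence $m_k$ with
\begin{equation}\label{scale}
ak/1.1\le m_k/m_{k-1}\le1.1\,ak .
\end{equation}
The letters $\varphi$ and $\chi$ denote positive functions which vary by at most a bounded factor on each range $[k/2,k]$. Let $\cK(\varphi)$ be the set of series with $f_k=O(\varphi(k)m_k)$. Multiplication and division by $x$ take $\cK(\varphi)$ into $\cK(\varphi/k)$ and $\cK(k\varphi)$ respectively. The next lemma is in the spirit of \cite{Ben,Bor}.

\begin{lemma}\label{closure}
Let $h\in\cK(\chi)$ with $h(0)=0$.
\begin{enumerate}
\item $\cK(\chi)$ is closed under products, and under substituting its elements without constant term into convergent series.
\item Let $f\in\cK(\varphi)$ with $f=O(x^i)$. In the sum
\[
[x^k]f(x+xh)=\sum_nf_n[x^{k-n}](1+h)^n,
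\]
the term $n=k-j$ is $O(0.55^j\varphi(k)m_k)$ for $j\le k/2$, and the other terms total $O(k^{-i}\chi(k)m_k)$. So $f(x+xh)\in\cK(\varphi+k^{-i}\chi)$.
\item The compositional inverse of $x+xh$ lies in $\cK(\chi/k)$.
\item Let $Y$, $H$ and $\Phi$ have nonnegative coefficients, with $Y(0)=H(0)=0$ and $\Phi$ convergent. Suppose that $Y\preceq z\,\Phi(Y+H(z))$, where $z=x/(1-CY)$. If $H\in\cK(\varphi)$, then $Y\in\cK(k^i)$ for some $i$. If $H$ converges, so does $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the estimates we may take all coefficients nonnegative. Let $\bar h$ be $h$ truncated at degree $k/2$, and let $\varrho=4/(ak)$. Stirling's formula and \eqref{scale} give
\[
\bar h(\varrho)\le C/k,\qquad \varrho^{-k}\le C\,0.75^km_k,\qquad m_{k-j}\varrho^{-j}\le0.55^jm_k\quad(j\le k/2).
\]
Since $(h-\bar h)^2=O(x^{k+1})$, for convergent $\Phi$ and large $k$ we get
\[
[x^k]\Phi(h)=[x^k]\Phi(\bar h)+\sum_{j<k/2}h_{k-j}[x^j]\Phi'(\bar h)\le C\chi(k)m_k\bigl(\Phi(C/k)+\Phi'(C/k)\bigr).
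\]
This proves (1), since a convergent series in several variables is majorized by a convergent series in their sum. It also gives $[x^k](1+h)^n=O(n\chi(k)m_k)$ uniformly for $n\le2k$. Part (3) follows by Lagrange inversion.

In (2), for $j\le k/2$ use $[x^j](1+h)^{k-j}\le\varrho^{-j}(1+C/k)^k$. For $n<k/2$ use the bound on powers just proved, together with $m_nm_{k-n}\le C(1.21\,n/k)^nm_k$.

In (4), induction on the coefficients shows that $Y$ is majorized by the solution of the corresponding equality. By the implicit function theorem, that solution is a convergent series in $z$ and $H(z)$. Now invert $x=z(1-CY)$ and use (1)--(3).
\end{proof}

Taking $m_k=a^kk!$ shows that the operations in the lemma do not increase the rate.

\section{Counting cores}\label{seccount}

In this section we work in the $O(N)$ model. Let $\PP_n=\sum_Gc_G\Psi^{-2}d'\alpha$, a positive measure on the four-leg cores with $n$ vertices. Let $P_n$ be its total mass, and put $a(c)=\rate\sum P_nx^n$. We compare with a theory having two cutoffs. Let
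\[
W_j(x)=\sum_G\frac{x^n}{|\Aut G|}\int_{[e^{-M},1]^E}\Psi^{-2}\,d\alpha,
\]
summed over all untyped connected graphs with $j$ legs. Cutting an edge $e$ on a cycle and using $\Psi_G\ge\alpha_e\Psi_{G\setminus e}$ gives $W_0\preceq e^{2M}W_2\preceq e^{4M}W_4$.

\begin{lemma}\label{gauss}
We have $\rate W_4\le1$, and $\rate W_4\to1$ as $M\to\infty$.
\end{lemma}

\begin{proof}
The sharp Sobolev inequality on $\RR^4$ is $\|f\|_4^2\le S\|\nabla f\|_2^2$ with $S^2=3/(32\pi^2)$, see \cite{Ta}. We will use
\begin{equation}\label{one}
\frac{(16\pi^2S^2)^n(4n-1)!!}{24^n\,n!}=e^{o(n)}n! .
\end{equation}
Let $\mathsf C=\int_{e^{-M}}^1e^{\alpha\nabla^2}d\alpha$, a smooth positive kernel. Up to a factor $16\pi^2$ for each loop, the integral in $W_j$ is the position space amplitude of $G$ with propagator $\mathsf C$ and one vertex fixed.

By positivity, this amplitude can only increase when $\mathsf C$ is periodized on a torus of side $L$. Let $\phi$ be the Gaussian field on the torus with this covariance. By Wick's theorem and H\"older's inequality,
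\[
[x^n]W_4\le C\frac{(16\pi^2)^n}{24^nn!}\,\EE\,\partial_u^4\|\phi+u\|_4^{4n}\big|_{u=0}\le Cn^4\frac{(16\pi^2)^n}{24^nn!}\,\EE\|\phi\|_4^{4n-4},
\]
with $C$ depending on $L$. Gaussian concentration \cite{Bo} gives $\EE\|\phi\|_4^{4n}\le e^{o(n)}S_L^{2n}(4n-1)!!$, where $S_L=\sup\|f\|_4^2/\langle f,\mathsf C^{-1}f\rangle$. Take a partition of unity $\sum\chi_i^2=1$ by coordinate patches at scale $L$. Then
\[
\|f\|_4^2\le\sum_i\|\chi_if\|_4^2\le S\bigl(\|\nabla f\|_2^2+O(L^{-2})\|f\|_2^2\bigr).
\]
The symbol of $\mathsf C^{-1}$ is at least $\max(1,k^2)$, so $S_L\le S+O(L^{-2})$. Letting $L\to\infty$ and using \eqref{one} gives the upper bound.

Now let $\phi$ be the field on $\RR^4$ and let $B$ be a ball. The series
\[
\sum_n\frac{(16\pi^2x)^n}{24^nn!}\,\EE\Bigl(\int_B\phi^4\Bigr)^n
\]
is majorized by $\exp(|B|W_0)$, so its rate is at most $\rate W_4$. For $f\ge0$ supported in $B$ with $\|f\|_{4/3}=1$, the expectation is at least $\EE\langle\phi,f\rangle^{4n}=(4n-1)!!\langle f,\mathsf Cf\rangle^{2n}$. A dilation changes the range of $\alpha$ to $[e^{-M/2},e^{M/2}]$. By monotone convergence and the dual Sobolev inequality, the supremum of $\langle f,\mathsf Cf\rangle$ over $B$ and $f$ therefore tends to $S$.
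\end{proof}

Given $y\in[0,\infty)^E$ and $\zeta\le1$, call an interval $[j,j+1)$, with $j$ a nonnegative integer, \emph{thin} if it contains at most $\zeta n$ of the $y_e$. Call an edge thin if its $y_e$ lies in a thin interval.

\begin{lemma}\label{thin}
At most $C_\Lambda^n\,\zeta^{k/2}n!$ four-leg skeletons with $n$ vertices admit a $y$ with $\cL(y)\le\Lambda n$ and at least $k$ thin edges. At most $C^ne^{-Kn/32}n!$ have diameter greater than $Kn/\log n$.
\end{lemma}

\begin{proof}
We have $|E(U)|\le2|U|-2$, with equality for $U=V$. So $E$ is a disjoint union of two spanning trees \cite{NW}, and one of them avoids at least $k/2$ thin edges. Cut all the edges outside that tree. There are at most $C^n$ choices for the resulting tree with its four legs marked. Record $\lfloor y_f\rfloor$ for every half-edge, working outwards from a leg by three differences at each vertex. These differences have total absolute value at most $3(\Lambda+1)n$, so there are at most $C_\Lambda^n$ records. If $k_j$ cut edges have label $j$, they can be rejoined in at most $\prod_j(2k_j)^{k_j}\le(2n)^n\zeta^{k/2}$ ways.

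For the second claim, let $y_e$ be the distance from $e$ to the nearest vertex with a leg, and take $\zeta=n^{-1/2}$. Then $\cL\le4n$. At least $\diam(G)/8-1$ intervals are occupied, and at most $2\sqrt n$ of them are not thin.
\end{proof}

\begin{prop}\label{rateP}
We have $a(c)\le1$, and $a(c)\to1$ as $c\to0$.
\end{prop}

\begin{proof}
\emph{Lower bound.} If $c\le e^{-M}$, every skeleton with lengths in $[e^{-M},1]$ is a core. Every connected four-leg graph arises from a skeleton or a single vertex by inserting connected two-leg graphs into edges and legs. Such an insertion multiplies $\Psi$ by the polynomial of the inserted graph and lengthens the edge. Since $w_N\ge1$,
\[
W_4\preceq x(1+W_2)^4+M\sum_{n\ge2}P_nx^n(1+W_2)^{2n+2}.
\]
Lemma~\ref{closure}(4), with $Y=W_4$, gives $\rate W_4\le a(c)$. Now use Lemma~\ref{gauss}.

\emph{Upper bound.} Write $P_n$ as a sum of integrals of $I(y)dy$ over cores with $0\le\min y\le1$. Fix a small $\delta>0$. By Lemma~\ref{power}(1), each of the following parts contributes $O(n!)$.
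\begin{itemize}
\item The part with $\cL(y)>\Lambda n$, for a large $\Lambda$ independent of $\delta$, by \eqref{zero}.
\item The part with more than $\delta n$ thin edges, for a small $\zeta=\zeta(\delta)$, by Lemma~\ref{thin}.
\item The graphs with $w_N>e^{\delta n}$. Indeed, Jensen's inequality gives $w_N^q\le w_{N^q}$, so these graphs have $w_N\le e^{-(q-1)\delta n}w_{N^q}$. Use \eqref{zero} with $q$ large.
\end{itemize}
We compress the remaining $y$ into a bounded range. Below, $\delta'$ denotes quantities tending to $0$ with $\delta$, and $n$ is large.

Call a maximal run of consecutive thin intervals \emph{long} if its length is at least $1/\delta$. Let $\Xi\subset[0,\infty)$ be the complement of the long runs. At most $2/\zeta$ intervals are not thin, so $|\Xi|\le M-1$ for some $M=M(\delta)$. Put $\iota(u)=|\Xi\cap[0,u]|$. Then $I(\iota(y))$ is given by \eqref{trop} with all integrals restricted to $\Xi$. The exponential factor can only increase, since $\partial K\ge4$. We claim that $\Theta$ increases by a factor of at most $e^{\delta'n}$.

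The number $d_T(u)$ is the number of components of $T\cap H_u$ on the vertices of $H_u$, minus the number of components of $H_u$. Unless $T\subseteq H_u$, each of the former components meets an edge of $T\setminus H_u$. So $d_T(u)\le\partial H_u$. If $d_T(u)>0$, add to $T$ an edge of $H_u$ joining two components of $T\cap H_u$, and remove an edge outside $H_u$ from the cycle created. This exchange lowers $d_T(u)$ by one and raises $d_T$ nowhere.

Each long run contains a point where $\partial H_u$ is at most $\delta$ times its integral over the run. Make $d_T$ vanish at that point, and then work outwards. Since $d_T$ jumps by at most one for each $y_e$ passed, at most $\delta(\Lambda+1)n$ exchanges in all give a tree $T'$ with $d_{T'}\le d_T$ and with $d_{T'}=0$ off $\Xi$. Thus $\int d_{T'}\le\int_\Xi d_T$. Each $T'$ comes from at most $e^{\delta'n}$ trees $T$, which proves the claim.

Put $y_e'=\iota(\lfloor y_e\rfloor)+y_e-\lfloor y_e\rfloor\in[0,M]$. This equals $\iota(y_e)$ except on the at most $\delta n$ edges with $y_e\notin\Xi$, where the two differ by less than $1$. Since $|\partial\log I/\partial y_e|\le1$, we obtain $I(y)\le e^{\delta'n}I(y')$.

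The map $y\mapsto y'$ is piecewise a translation, and it is at most $e^{\delta'n}$ to one. To see this, note that there are polynomially many choices of $\Xi$, because $y_e\le\Lambda n$, and at most $e^{\delta'n}$ choices of the exceptional edges. These data and $y'$ determine the other $y_e$. The integer parts on the exceptional edges can be recorded one at a time, as differences from an adjacent edge already known. This takes at most $\delta n$ integers of total absolute value at most $(4\Lambda+1)n$.

Hence $P_n\le e^{\delta'n}[x^n]W_4+O(n!)$. Apply Lemma~\ref{gauss} and let $\delta\to0$.
\end{proof}

\section{Majorants and main result}\label{secmain}

Collect the unknowns of \eqref{six} in the series
\[
Y=|\eps|+|\gamma_*|+|\omega|+|r|+(|\nu|+|\dot\nu|)/x,
\]
which has no constant term. For a four-leg skeleton and a large constant $C$, put
\[
\mathcal I_G=x^n(1-CY)^{-n}\int_{\text{cores}}e^{C\cL Y}\,\Psi^{-2}d'\alpha .
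\]

\begin{lemma}\label{major}
The terms of $G$ in $\cA$ and $\cB$ are majorized by $Cc_G\mathcal I_G$. The term of $G$ in $\cS$ is majorized by $Cc_G\sum_e\diam(G\setminus e)\,\mathcal I_{G\setminus e}$. The same holds for the dotted sums, with an extra factor $n$.
\end{lemma}

\begin{proof}
At the fixed point, $F_G=\Psi^{-2}J^{\eps-2}\exp(\eps L_1-\gamma_*L_2)$. By Lemma~\ref{power}(2) the exponential is majorized by $e^{C(n+\cL)Y}$, and so are the factors $\alpha_e^{-\omega}$ and $\tau_v^{-\omega}$ produced by a mark. Expand according to the set of vertices receiving $\nu$. By Lemma~\ref{forms}, applying $J^{\eps-2}$ to the vertices gives a series majorized by
\[
\bigl(x+e^{2+|\eps|}|\nu|\bigr)^n\preceq x^n(1-CY)^{-n}.
\]
A marked vertex is treated in the same way.

The total $\sigma$ is $2\gamma_*$ for four legs and $\gamma_*$ for two legs, less $\omega$ if there is a mark. In particular it does not grow with $n$. The extra factor in $B_G$ thus costs $2\int_0^1e^{C|\log\lambda|Y}d\lambda=2/(1-CY)$. For $S_G$, Lemmas~\ref{cut} and \ref{forms} reduce the estimate to that for $G\setminus e$, with the same integral over $\lambda$.
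\end{proof}

\begin{lemma}\label{solve}
Suppose all six sums in \eqref{six} are majorized by $F(z)$, where $F(z)=\sum_{n\ge2}F_nz^n$ with $F_n\ge0$, and $z=x/(1-CY)$. Then
\begin{equation}\label{Ybound}
Y\preceq x\,\Phi\bigl(x+F(z)/x^2-F_2\bigr)
\end{equation}
for a convergent series $\Phi$. Consequently Lemma~\ref{closure}(4) applies with $H=z+F(z)/z^2-F_2$.
\end{lemma}

\begin{proof}
Write each sum as $x^2$ times a constant plus a remainder vanishing at $0$. The remainders are majorized by $F(z)/x^2-F_2$. By \eqref{six}, $\gamma_*$ is an analytic function of $\cS$, and
\[
\eps=2\gamma_*-\cA/x,\qquad \omega=(\cA-\dot\cA)/x .
\]
Also $r$ is $\dot\cS/(\omega-\gamma_*)$ times an analytic function of $\gamma_*$ and $\omega$, and $(\omega-\gamma_*)/x$ has constant term $-b_1\ne0$. So each of $\eps,\gamma_*,\omega,r,\nu/x,\dot\nu/x$ is $x$ times a convergent series in $x$ and the remainders. This proves \eqref{Ybound}. The last claim follows from $x\preceq z$ and $F(z)/x^2=(1-CY)^{-2}F(z)/z^2$.
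\end{proof}

\begin{thm}\label{conv}
Suppose that in a model the sum of $c_G$ over the skeletons with $n$ vertices is at most $C^n$. Then the minimally subtracted $\beta$ and $\gamma$ have positive radius of convergence. This applies to the planar model, and to every model generated under insertion by finitely many skeletons.
\end{thm}

\begin{proof}
By Lemmas~\ref{power}(1) and \ref{major} we may take $F_n=C^n$ in Lemma~\ref{solve}. So $Y$ converges, and by \eqref{quad} so does $g_*(x)$. Finally $b=\eps\circ g_*^{-1}$ and $\gamma=\gamma_*\circ g_*^{-1}$. Plane graphs and trees of insertions are both exponential in number.
\end{proof}

We return to the $O(N)$ model. Put $\psi(k)=k/\log(k+2)$.

\begin{lemma}\label{class}
Let $m_k$ satisfy \eqref{scale} and $P_k=O(m_k)$. Then $Y\in\cK(k^2\psi)$ and $\eps,\gamma_*\in\cK(k\psi)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{power}(1) and \eqref{zero}, we can choose $\Lambda$ so that
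\begin{equation}\label{tail}
\int_{\cL>\Lambda n}e^{\cL/24}\,d\PP_n\le C\,2^{-n}m_n .
\end{equation}
By Lemma~\ref{thin}, the same bound holds for the graphs of diameter greater than $C\psi(n)$. Put $\Sigma_\varphi=\sum_{n\ge2}\varphi(n)m_nz^n$, with $z=x/(1-CY)$ and $C$ large. Lemma~\ref{major} now gives, separately for each $n$ and up to constant factors,
\begin{equation}\label{sums}
\cA,\cB\preceq\Sigma_1,\qquad \cS\preceq\Sigma_\psi,\qquad \dot\cA,\dot\cB\preceq\Sigma_k,\qquad \dot\cS\preceq\Sigma_{k\psi}.
\end{equation}
For the two-leg sums we used $w_N(G)\le Nw_N(G\setminus e)$. By Lemma~\ref{solve}, $Y\in\cK(k^i)$ for some $i$.

If $Y\in\cK(\chi)$, then $\Sigma_\varphi\in\cK(\varphi+\chi/k^2)$ by Lemma~\ref{closure}(2). So \eqref{Ybound} improves the bound to $Y\in\cK(k^2\psi+\chi/k)$. After finitely many steps, $Y\in\cK(k^2\psi)$. Then $\cA,\cS\in\cK(\psi)$ by \eqref{sums}, and \eqref{six} gives the claim on $\eps$ and $\gamma_*$.
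\end{proof}

It remains to exclude cancellation. Let $\mathcal M$ be the part of $\dot\cA$ in which a vertex is marked and carries $x\delta_0$. Thus
\[
\mathcal M=\sum_nx^n\int\sum_v\mathcal D_v(x)\,d\PP_n,
\]
where $\mathcal D_v$ is $\tau_v^{-\omega}e^{\eps L_1-\gamma_*L_2}J^{\eps-2}$ applied to $\delta_0$ at $v$ and to $\delta_0+\nu/x$ at the other vertices. On a large core these corrections exponentiate.

\begin{lemma}\label{expo}
For each four-leg core with $\cL\le\Lambda n$ and each vertex $v$, there is a real number $\vartheta$ with $|\vartheta|\le C_\Lambda$ such that, for every fixed $j$,
\[
[x^j]\mathcal D_v=(n\vartheta)^j/j!+o(n^j)
\]
as $n\to\infty$, uniformly in the core and in $v$.
\end{lemma}

\begin{proof}
The property is preserved by products. It holds for $\tau_v^{-\omega}e^{\eps L_1-\gamma_*L_2}$, because $L_1$, $L_2$ and $\log\tau_v$ are real and $O(n)$.

In the coefficient of $x^j$ of the remaining factor, the terms with $\nu$ at fewer than $j$ vertices total $O(n^{j-1})$. The rest is a sum over $j$-element sets $U\subset V\setminus\{v\}$ of $J^{-2}$, applied to $\nu_2=[x^2]\nu$ on $U$ and to $\delta_0$ elsewhere.

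Use the coordinates $\sqrt{\alpha_e}k_e$ on $\RR^E$, and let $\Pi$ be the orthogonal projection onto the cycles. Then $J=\det(1+\Pi\sum_{u\in U}q_u)$, where $q_u$ is a matrix of norm at most $1/16$ supported on the edges at $u$. Since $\sum_{e,f}\Pi_{ef}^2=n-1$, at most $n^{3/2}$ entries of $\Pi$ exceed $n^{-1/4}$ in absolute value. So for all but $o(n^j)$ sets $U$, no two vertices of $U$ are adjacent, and all entries of $\Pi$ between edges at different vertices of $U$ are at most $n^{-1/4}$. For these sets, $J^{-2}=\prod_{u\in U}\det(1+\Pi q_u)^{-2}+o(1)$, uniformly on $\DD^U$.

Let $\vartheta_u$ be $\det(1+\Pi q_u)^{-2}$ applied to $\nu_2$. It is bounded. It is also real, because $\nu_2$ is a real integral of differences $\delta_Q-\delta_0$ with $Q$ real. The sum over $U$ is therefore $(\sum_u\vartheta_u)^j/j!+o(n^j)$.
\end{proof}

\begin{thm}\label{main}
Let $N\ge1$. The minimally subtracted beta function and field anomalous dimension of $O(N)$ symmetric $\phi^4$ theory satisfy
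\[
\limsup_{k\to\infty}\Bigl(\frac{|\beta_k|}{k!}\Bigr)^{1/k}=1,\qquad
\limsup_{k\to\infty}\Bigl(\frac{|\gamma_k|}{k!}\Bigr)^{1/k}\le1 .
\]
In particular, both Borel transforms are holomorphic at the renormalon positions $6j/(N+8)<1$. In dimension $4-2\eps$, the $\eps$-expansion of the correction to scaling exponent has rate exactly $6/(N+8)$, and that of $\eta$ has rate at most $6/(N+8)$.
\end{thm}

\begin{proof}
\emph{Upper bounds.} By Proposition~\ref{rateP}, Lemma~\ref{class} applies with $m_k=a^kk!$ for every $a>1$. So $\eps$, $\gamma_*$ and $\omega$ have rate at most $1$ as series in $x$. By \eqref{quad},
\[
g_*=-x\exp\int_0^x\Bigl(\frac{\eps'(u)}{\omega(u)}-\frac1u\Bigr)du,
\]
which also has rate at most $1$. By Lemma~\ref{closure}, the bound persists when we change variable from $x$ to $g_*$ or to $\eps/b_1$. This proves all the upper bounds.

\emph{Lower bounds.} Write $\omega=\Omega(-\eps/b_1)$. The series $\Omega$ does not depend on $c$, and $\rate\Omega\le\rate b$ by the definition of $\omega$ and Lemma~\ref{closure}. By Proposition~\ref{rateP}, it suffices to prove $\rate\Omega\ge a$ whenever $a=a(c)>0$.

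Suppose instead that $\rate\Omega<a/q$ for some $q\in(1,1.1]$. Put
\[
m_k=a^kk!\,\max_j\frac{P_j}{a^jj!}\,q^{-|k-j|}.
\]
This sequence satisfies \eqref{scale} and $P_k\le m_k$. Any $j$ attaining one of the maxima has $P_j=m_j$. There are infinitely many such $j$, since otherwise $m_k=O((a/q)^kk!)$, contrary to the definition of $a$.

As $m_k$ is at least a constant times $(a/q)^kk!$, we have $\Omega\in\cK(1)$. Lemmas~\ref{class} and \ref{closure}(2) give $\omega\in\cK(k\psi)$, and so $\dot\cA\in\cK(\psi)$ by \eqref{six}. Every term of $\dot\cA-\mathcal M$ contains $r$ or $\dot\nu/x$, so
\[
\dot\cA-\mathcal M\preceq CY\Sigma_k=Cx^3\,(Y/x)(\Sigma_k/x^2)\in\cK(\psi).
\]
Hence $\mathcal M\in\cK(\psi)$.

Take $\Lambda$ as in \eqref{tail}, and take $K\ge C_\Lambda$ with $C_\Lambda$ from Lemma~\ref{expo}. The series $\mathcal M(xe^{Kx})$ also lies in $\cK(\psi)$, so its $k$th coefficient is $o(km_k)$. Write this coefficient as $\sum_jM_{k,j}$, where
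\[
M_{k,j}=\int\sum_v[x^j]\Bigl(e^{nKx}\,\mathcal D_v(xe^{Kx})\Bigr)d\PP_n,\qquad n=k-j .
\]
By \eqref{sums} and Lemma~\ref{closure}(2), the terms with $j>k/2$ total $O(\psi(k)m_k)$, and $|M_{k,j}|\le C\,0.55^jkm_k$ for $j\le k/2$.

Fix $j\ge1$. The cores with $\cL>\Lambda n$ contribute $o(km_k)$ to $M_{k,j}$, by \eqref{tail}. On the other cores, Lemma~\ref{expo} shows that each summand is
\[
n^j(K+\vartheta)^j/j!+o(n^j),\qquad\text{with }K+\vartheta\ge0 .
\]
Since $n^{j+1}P_n=O(km_k)$, we get $\liminf_kM_{k,j}/(km_k)\ge0$. Finally $M_{k,0}=kP_k$. Along the indices with $P_k=m_k$, Fatou's lemma therefore gives $\liminf\sum_jM_{k,j}/(km_k)\ge1$. This is a contradiction.
\end{proof}

\section{Conclusion}

Theorem~\ref{main} determines the Borel radius of the minimally subtracted $\phi^4$ beta function, and Theorem~\ref{conv} shows that its divergence is due to the number of graphs. Both rest on \eqref{quad}. In a theory with one coupling, minimal subtraction records only the fixed point, where the operator $\theta$ that produces the factorial growth of chord diagram expansions acts by scalars.

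Several questions remain. We have found an upper limit, and have not proved the finer prediction $\beta_k\sim C(-1)^kk!\,k^{3+N/2}$ of \cite{MWB}. We have not continued the Borel transform beyond the unit disc, so Borel summability and the absence of the more distant renormalons in the full theory are still open. We have given no lower bound for $\gamma$ and have not treated the mass anomalous dimension. Finally, with several couplings \eqref{quad} has no direct analogue, and our argument does not apply.

\end{document}
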